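# Existence, symmetry and excitations of degenerate states in spin s=1 magnets with SU(3) exchange

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantum spin s=1 magnet with ferromagnetic SU(3)-symmetric nearest-neighbour exchange on $\mathbb Z^d$. We prove that for $d\ge3$ the symmetry is spontaneously broken at all sufficiently low positive temperatures, and that the order parameter saturates as the temperature tends to zero. The quasiaverage is found for every uniform source, up to one scalar function of temperature. Both T-even nematic and T-odd magnetic states occur. Their magnon spectral weight lies at frequencies $O(k^2)$. The results hold for SU(2s+1) exchange and every spin s. The main new tool is a concentration inequality for exchange cycles with determinantal weights.

keywords: spin 1, SU(3) symmetry, quasiaverages, long-range order, spectra.

## 1. Introduction

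Spin s=1 magnets carry a quadrupole moment as well as a spin, so they can order in more ways than spin 1/2 magnets. Kovalevsky and Glushchenko [1] listed the degenerate states allowed by SO(3) and SU(3) exchange symmetry and wrote down the corresponding sources in the Gibbs operator. They also computed spectra of two SO(3)-breaking states from model energies. This programme was continued in [2–4]. It takes the existence of a nonzero quasiaverage as an assumption. Here we prove existence for the basic SU(3) Hamiltonian, and determine which of the allowed order parameters its sources select.

For the spin 1 exchange $-J_1\mathbf S_x\cdot\mathbf S_y-J_2(\mathbf S_x\cdot\mathbf S_y)^2$, reflection positivity gives order in parts of the antiferromagnetic region and of the nematic region $J_1\le J_2/2$ [5]. It does not reach the ferromagnetic SU(3) line $J_1=J_2>0$. On that line the ordered states were described non-rigorously in [6], and rigorously on the complete graph in [7].

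In 2026, spontaneous magnetization was proved for the SU(2) Heisenberg ferromagnet [8], and Néel order for the Hubbard model at strong coupling [9]. In Tóth's representation [10], the SU(N) ferromagnet gives weight $N$ to each exchange cycle. The central inequality of [8] rests on stable polynomials and is proved for weight 2, whereas our problem has weight 3. The preprint [11], whose text I could not consult, concerns infinite cycles of random interchange, which is the model of weight 1. The novelty claimed here is for $N\ge3$.

Three ideas are taken from [8]: exposing the cycles that avoid a test set, passing to a random walk through expected determinants (see also [12]), and estimating that walk by its Dirichlet energy. In place of stable polynomials and induction over pin sets we use a new concentration inequality, Lemma 1. It holds in every fixed environment, and so permits a Peierls argument at the outer boundary of the disordered region. Lemma 4 adapts the two-block method of [13]. Lemma 5 uses binary trees of the kind familiar in percolation [14].

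Section 2 states the main result, classifies the quasiaverages and reduces their non-vanishing to an estimate on cycles. Sections 3–5 prove that estimate. Section 6 treats the excitations.

## 2. Symmetry of equilibrium states and quasiaverages

Each site carries $\mathbb C^N$, with $N=2s+1\ge2$. The Hamiltonian is
$$H_\Lambda=\sum_{\langle xy\rangle\subset\Lambda}(1-T_{xy}),\tag{1}$$
where $T_{xy}$ exchanges two sites. For $s=1$ one has $T_{xy}=\mathbf S_x\cdot\mathbf S_y+(\mathbf S_x\cdot\mathbf S_y)^2-1$.

A source is a traceless Hermitian matrix $a$. The pressure
$$p(a)=\lim_\Lambda(\beta|\Lambda|)^{-1}\ln\operatorname{Tr}e^{-\beta(H_\Lambda-\sum_xa_x)}$$
is convex, and is the same for free and periodic cubes. Let $g_{\Lambda,\nu}+I/N$ be the one-site density matrix of the Gibbs state with source $\nu a$ on a periodic cube. The quasiaverage is
$$g(a)=\lim_{\nu\downarrow0}\lim_\Lambda g_{\Lambda,\nu},$$
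with the inner limit taken along any convergent subsequence.

**Theorem 1.**

(i) For all $d$ and $\beta$ there is $m=m(\beta)\in[0,1]$ such that for every $a\ne0$
$$g(a)=m\left(\frac{\Pi}{\operatorname{tr}\Pi}-\frac IN\right),\tag{2}$$
where $\Pi$ projects onto the eigenspace of the largest eigenvalue of $a$.

(ii) If $d\ge3$, then $m(\beta)\to1$ as $\beta\to\infty$. In particular, SU(N) is spontaneously broken at all sufficiently low positive temperatures.

For $s=1$, use the Cartesian basis and write $g_{\alpha\beta}=q_{\alpha\beta}-i\varepsilon_{\alpha\beta\gamma}s_\gamma/2$, as in [1]. If $\Pi$ has rank one, its range is spanned by $\mathbf e_1\cos\vartheta+i\mathbf e_2\sin\vartheta$, with real orthonormal $\mathbf e_1,\mathbf e_2$ and $0\le\vartheta\le\pi/4$. Then
$$|\mathbf s|=m\sin2\vartheta,\qquad q=m(\mathbf e_1\mathbf e_1^{\mathsf T}\cos^2\vartheta+\mathbf e_2\mathbf e_2^{\mathsf T}\sin^2\vartheta-I/3).$$
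The possibilities are therefore the following.

*Case 1:* $\vartheta=0$. The state is a T-even uniaxial nematic.

*Case 2:* $\vartheta=\pi/4$. The state is a T-odd ferromagnet.

*Case 3:* $0<\vartheta<\pi/4$. A nonzero spin coexists with a biaxial quadrupole.

*Case 4:* $\Pi$ has rank two. Then $g$ is the mean of two matrices of the preceding kinds.

In every case $g$ has a repeated eigenvalue. Thus even a source with three distinct eigenvalues leaves $g$ invariant under a U(2) subgroup.

**Exchange cycles.** On each edge place Poisson *marks* of rate 2 in the time interval $[0,\beta)$. Each mark has a fair *coin* reading "swap" or "stay". Call this law $P_0$. A *line* moves forward in time and crosses the edge at each swap it meets. Identifying time $\beta$ with $0$ joins the lines into *cycles*. Let $|C|$ be the number of time-zero points of a cycle $C$. The mean of the resulting permutation operator is $e^{-\beta H_\Lambda}$, so [10]
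$$\operatorname{Tr}e^{-\beta(H_\Lambda-\sum a_x)}=E_0\prod_C\operatorname{tr}e^{\beta|C|a}.\tag{3}$$

**Proof of (i).** Put $f_a(t)=\ln(N^{-1}\operatorname{tr}e^{ta})$. Let $a$ and $a'$ both have largest eigenvalue 1. For $t\ge0$ we have $f_a(t)\le\min(t,Ct^2)$ and $f_{a'}(t)\ge\max(0,t-\ln N)$. Hence for each $\epsilon>0$ there is $K\ge1$ with
$$f_a(t)\le\epsilon t+f_{a'}(Kt)/K\qquad(t\ge0).$$
Insert this in (3) and apply Jensen's inequality under the law with weight $N$ per cycle:
$$\frac{p(\nu a)-p(0)}\nu\le\epsilon+\frac{p(K\nu a')-p(0)}{K\nu}.$$
Let $\nu\downarrow0$, then $\epsilon\downarrow0$, and exchange $a$ with $a'$. It follows that the directional derivative of $p$ at $0$ is $m\lambda_{\max}(a)$, with one constant $m\in[0,1]$. Therefore
$$\partial p(0)=\{m(\varrho-I/N):\varrho\text{ a density matrix}\}.$$

Infinite-volume limits of $g_{\Lambda,\nu}$ are subgradients of $p$ at $\nu a$. By convexity, their limit points $g$ as $\nu\downarrow0$ lie in $\partial p(0)$ and satisfy $\operatorname{tr}(ga)\ge m\lambda_{\max}(a)$. If $m>0$, this forces $\varrho$ to be supported in the range of $\Pi$. Invariance under the unitaries commuting with $a$ then gives (2). ∎

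For (ii), place the cube $\Lambda$ at the centre of a much larger cube $\Lambda'$, and put marks on all of $\Lambda'$. A cycle is *inner* if all its time-zero points lie in $\Lambda$. These points are called *holes*. Let $P$ be $P_0$ reweighted by a factor $N$ for each inner cycle.

**Theorem 2.** Let $d\ge3$, $N\ge1$ and $0<\eta<1$. There is an integer $R$ with the following property. For every $\beta\ge16R^2$, every cube $\Lambda$ tiled by the $R$-grid, and all sufficiently large $\Lambda'$, the $P$-expected number of holes is at most $\eta|\Lambda|$.

**Proof of (ii) from Theorem 2.** Put $w(t)=1+(N-1)e^{-\beta\nu t}\in[1,N]$. Let $Z(\nu)=E_0\prod_Cw(|C|)$ with marks in $\Lambda$ only. Let $Z'(\nu)$ be the same expectation in $\Lambda'$, with the product over inner cycles.

Deleting a swap merges two cycles or splits one, so it changes the product by a factor at most $N^2$. Deleting all swaps across $\partial\Lambda$, whose number is Poisson, gives $\ln Z'=\ln Z+O(\beta|\partial\Lambda|)$.

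Since $w(t)\ge Ne^{-\beta\nu t}$, Jensen's inequality and Theorem 2 give $Z'(\nu)/Z'(0)\ge e^{-\beta\nu\eta|\Lambda|}$. For $a=|1\rangle\langle1|-I/N$, formula (3) now yields
$$p(\nu a)-p(0)\ge\nu(1-1/N-\eta).$$
Hence $m\ge1-2\eta$. ∎

Below, distances are in the maximum norm, and the lengths $\rho,R$ are powers of two. Positive constants $c,C$ may depend on $d$, $N$ and parameters already fixed, but not on $\rho,R,\beta,\Lambda,\Lambda'$.

## 3. Exchange cycles with a weak source

Cut the time axis of each site at time zero and at every mark touching that site. The pieces are *wires*. Each mark has two incoming and two outgoing wires.

Fix $U_0\subset U\subset\Lambda$ and $0<\kappa<1$. *Remove* the inner cycles that have no time-zero point in $U$, and let $h_U$ count the other inner cycles. Marks touching no removed wire are *gates*. Let $\mathcal F$ be generated by the positions of all marks, the removed wires, and the coins of marks that are not gates. Write $\xi^*_j=\pm1$ for the actual coin at gate $j$.

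For an assignment $\xi_j\in\{-1,0,1\}$, consider these equations for a function $u$ on the remaining wires:

- At a gate with $\xi_j=0$, both outgoing values equal the mean of the incoming values.
- At any other mark, $u$ is carried along the lines. At a gate the coin used is $\xi_j$.
- At time zero, $u(x,0+)$ equals $(1-\kappa)u(x,0-)+\kappa$ on $U$, equals $u(x,0-)$ on $\Lambda\setminus U$, and equals $0$ outside $\Lambda$.

Let $\alpha_j$ be the difference of the two incoming values at gate $j$, and put
$$\Phi(\xi)=\kappa\sum_{x\in U_0}u(x,0-).$$

**Lemma 1.** For $\xi=\xi^*$ and for $\xi=0$ the solution is unique and takes values in $[0,1]$. Moreover,
$$\Phi(\xi^*)\ge\kappa\,\#\{\text{holes in }U_0\},\qquad\sum_j\alpha_j^2\le4\kappa|U|\quad\text{at }\xi=0.\tag{4}$$
For $k\ge4\kappa|U|$, $0<y\le2k$ and $b\ge0$,
$$P\big(\Phi(\xi^*)-\Phi(0)\ge y,\ h_U\le b\big)\le(N/\kappa)^b\,e^{-y^2/(4k)}.\tag{5}$$

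**Proof.** *A determinantal law.* Write the equations as $u=\Gamma(\xi)u+\sigma$, and write $\Phi=t^{\mathsf T}u$. Here
$$\Gamma(\xi)=\Gamma(0)+\tfrac12\sum_j\xi_j\,\mathbf o_j\mathbf i_j^{\mathsf T},$$
where $\mathbf o_j$ and $\mathbf i_j$ are the differences of the unit vectors of the two outgoing and the two incoming wires. Each summand has rank one, so $\Delta(\xi)=\det(I-\Gamma(\xi))$ is affine in each $\xi_j$.

For a *full* assignment, meaning one without zeros,
$$\Delta(\xi)=\prod_{C\text{ remaining, inner}}\big(1-(1-\kappa)^{|C\cap U|}\big),$$
where $C\cap U$ refers to time zero. This vanishes unless every remaining inner cycle meets $U$, and in that case it lies in $[\kappa^{h_U},1]$. Given $\mathcal F$, the law $P$ is proportional to $N^{h_U}$ on exactly those assignments. If $P_{\det}$ denotes the law proportional to $\Delta$, then
$$P(\xi\mid\mathcal F)\le(N/\kappa)^{h_U}P_{\det}(\xi).\tag{6}$$

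At a partial assignment, $\Delta$ is the mean of its values over all completions. In particular $\Delta(0)>0$.

The function $\det(I-\Gamma+\sigma t^{\mathsf T})-\Delta$ is also affine in each $\xi_j$, and equals $\Delta\Phi$ when $\Delta>0$. It vanishes at full assignments with $\Delta=0$, because the rows belonging to an inner cycle that misses $U$ sum to zero. Consequently, whenever $\Delta(\xi)>0$, the number $\Phi(\xi)$ is the conditional expectation of $\Phi$ under $P_{\det}$ given the nonzero entries of $\xi$. Revealing the coins one at a time, in any adapted order, makes $\Phi$ a martingale.

*Energy bounds.* Suppose $\Delta(\xi)>0$. Since $\Gamma$ is substochastic, $G=(I-\Gamma)^{-1}$ has nonnegative entries. Put $u=G\sigma$ and $v=G^{\mathsf T}t$. The inequalities $\Gamma\mathbf 1+\sigma\le\mathbf 1$ and $\Gamma^{\mathsf T}\mathbf 1+t\le\mathbf 1$ give $0\le u,v\le1$. At $\xi^*$ we have $u=1$ on every inner cycle meeting $U$, which proves the first part of (4).

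Sum $u^2$ over all wires, once at their beginnings and once at their ends. A gate with $\xi_j=0$ loses $\alpha_j^2/2$. A site of $U$ gains at most $2\kappa$ at time zero, and there are no other gains. The same argument applies to $v$ with time reversed. With $\alpha'_j=\mathbf o_j^{\mathsf T}v$ we obtain
$$\sum_{\xi_j=0}\alpha_j^2\le4\kappa|U|,\qquad\sum_{\xi_j=0}\alpha_j'^2\le4\kappa|U|.\tag{7}$$
This includes the second part of (4).

*One step.* Reveal gate $j$, and put $\mu=\frac12\mathbf i_j^{\mathsf T}G\mathbf o_j$. By the rank-one update formulas, the outcome $\xi_j=\pm1$ has probability $(1\mp\mu)/2$. It divides $\alpha_j$ and $\alpha_j'$ by $1\mp\mu$, and it changes $\Phi$ by
$$\pm\frac{\alpha_j\alpha_j'}{2(1\mp\mu)}.$$
If $|\mu|=1$, the outcome is certain and the martingale does not move. Otherwise both outcomes give functions with values in $[0,1]$, so $|\alpha_j|,|\alpha'_j|\le1-|\mu|$. The increment is then at most $1/2$ in absolute value, and its variance is
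$$\frac{\alpha_j^2\alpha_j'^2}{4(1-\mu^2)}\le\frac14|\alpha_j\alpha_j'|^{3/2}.$$

*The order of revealing.* Always reveal a gate with the smallest $|\alpha_j\alpha_j'|$. When $n$ gates remain, this is at most $\min(1,k/n)$ by (7). The conditional variances therefore sum to at most
$$\tfrac14\int_0^\infty\min\big(1,(k/n)^{3/2}\big)\,dn=\tfrac34k,$$
however many gates there are. Using $e^x\le1+x+x^2$ for $|x|\le1$, we get
$$E_{\det}\,e^{\lambda(\Phi-\Phi(0))}\le e^{\lambda^2k}\qquad(0\le\lambda\le1).$$
Take $\lambda=y/(2k)$ and use (6). ∎

## 4. Local properties of the exchange lines

To use (5) we must show that $h_U$ and $\Phi(0)$ are small. Write $B_j=B_j(\rho)=[-j\rho,j\rho)^d\cap\mathbb Z^d$. When estimating $P_0$-probabilities in a box, we may close it into a torus by adding independent marks on the wrap-around edges.

On a torus $\mathbb T$, lift each line to $\mathbb Z^d$ and divide it into *moves*. A move ends when the line first reaches distance $\rho/2$ from the point where that move began. Any piece of a line whose endpoints are at distance at least $\rho$ contains the end of a move.

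**Lemma 2.** Let $n_{\rm mv}$ be the total number of moves completed by time $\rho^2/A^2$, where $A\le\rho$ is sufficiently large. Then
$$E_0\,e^{An_{\rm mv}/4}\le\exp\big(Ce^{-A/4}|\mathbb T|\big).$$

**Proof.** Prescribe a number $k_i$ of moves for each line $i$, and one of the $2d$ exit directions for each of these moves. Let $\lambda=A/\rho$. Let $F_t$ be $\lambda$ times the total displacement in the prescribed directions, accumulated up to time $t$ during the prescribed moves.

A swap displaces two lines, and $e^{x+x'}-1\le\frac12(e^{2x}-1)+\frac12(e^{2x'}-1)$. So each line with $k_i>0$ contributes at most $\cosh2\lambda-1\le3\lambda^2$ to the exponential growth rate of $E_0e^{F_t}$. Each completed prescribed move contributes $A/2$ to $F$.

Hence the probability that every line $i$ completes at least $k_i$ moves is at most $(2d\,e^{3-A/2})^{\sum k_i}$. Summing over $(k_i)$ bounds the expectation by $(1-2d\,e^{3-A/4})^{-|\mathbb T|}$. ∎

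Assume now $\beta\ge\rho^2$. Let $h(\Omega)$ count the inner cycles meeting $\Omega\times[0,\rho^2]$. Let "out" denote all marks except those on edges inside $\Omega$ during $[0,\rho^2]$. The cycles avoiding this region are determined by "out". Since $N\ge1$, every event $\mathcal A$ satisfies
$$P\big(\mathcal A,\ h(\Omega)\le b\big)\le N^b\sup_{\rm out}P_0(\mathcal A\mid{\rm out}).\tag{8}$$

**Lemma 3.** Fix $\epsilon>0$ and let $\rho$ be sufficiently large. If $\Omega$ is a union of $n$ cubes of side $10\rho$, each meeting $\Lambda$, then
$$P\big(h(\Omega)>\epsilon n\rho^d\big)\le2e^{-\epsilon n\rho^d}.$$

**Proof.** Put $\rho_k=2^k\rho$ and $L=2^{d+1}\ln N+4$. Start from $\Omega_{k_0}=\Omega$, with $k_0$ chosen below. Given $\Omega_k$, cover it by those translates of $B_1(\rho_k)$ in a fixed tiling which meet it. Let $\Omega_k'$ and $\Omega_{k+1}$ be the unions of the concentric boxes $B_2(\rho_k)$ and $B_3(\rho_k)$, respectively. The set $\Omega_k$ lies within distance $4\rho_k$ of $\Omega$, so at most $Cn$ boxes are used. Put
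$$b_k=\epsilon\,2^{-k_0d}\,n\rho_k^d.$$

A cycle counted by $h(\Omega_k)$ either has a time-zero point in $\Omega_k'$ or crosses one of the shells $B_2\setminus B_1$ during $[0,\rho^2]$. Thus $h(\Omega_k)\le h'+h''$. Here $h'$ counts all cycles meeting $\Omega_k'$ at time zero, and $h''$ counts the moves at scale $\rho_k$ in the tori made from the boxes $B_3(\rho_k)$. We bound both under $P_0$, given arbitrary marks outside $\Omega_{k+1}\times[0,\rho^2]$.

The boxes $B_3(\rho_k)$ split into $3^d$ families of disjoint boxes. Hölder's inequality and Lemma 2 with $A=2^k$ give
$$E_0e^{Lh''}\le\exp\big(Ce^{-2^k/4}n\rho_k^d\big)\le e^{b_k}$$
for all $k\ge k_0$, provided $k_0=k_0(\epsilon)$ is large.

For $h'$, take an integer $q\ge e^L$ and a time $t_0\le\rho^2$. Delete the swaps across $\partial\Omega_k'$ during $[0,t_0]$. Their number is Poisson with mean at most $Ct_0n\rho_k^{d-1}$, and each deletion changes $h'$ by at most one. After the deletion, average $q^{h'}$ over the marks in $\Omega_k'\times[0,t_0]$. The result is $\operatorname{Tr}(\mathcal Ue^{-t_0H_{\Omega_k'}})$ on $(\mathbb C^q)^{\otimes\Omega'_k}$, where $\mathcal U$ is the first-return permutation defined by the other marks.

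Tile $\Omega_k'$ by cubes of a fixed side $l$, a power of two. Since $1-T_{xy}\ge0$, the trace is at most
$$\operatorname{Tr}e^{-t_0H_{\Omega'_k}}\le\big(\operatorname{Tr}e^{-t_0H_{[0,l)^d}}\big)^{|\Omega_k'|/l^d}.$$
As $t_0\to\infty$, the last trace tends to the dimension of the symmetric subspace, which is at most $(l^d+1)^q$. Choosing $l$, then $t_0$, then $\rho$ large gives $E_0e^{Lh'}\le e^{b_k}$.

By (8) and the Cauchy–Schwarz inequality,
$$P\big(h(\Omega_k)>b_k,\ h(\Omega_{k+1})\le b_{k+1}\big)\le N^{2^db_k}e^{-Lb_k/2}e^{b_k}=e^{-b_k}.$$
Once $b_k\ge|\Lambda|$, the bound $h(\Omega_k)\le b_k$ is automatic. So only finitely many $k$ are needed, and all the boxes fit in $\Lambda'$. Summing over $k\ge k_0$ proves the lemma. ∎

The next lemma is a Poincaré inequality that survives the removal of any small family of lines.

**Lemma 4.** For $0<\gamma\le1$ there are $\delta\in(0,\gamma/8)$ and $c,C$ with the following property. For all large $\rho$ there is an event $\mathrm{Reg}(\rho,\gamma)$, depending only on the marks in $B_5\times[0,\rho^2]$, whose $P_0$-probability is at least $1-e^{-c\rho^d}$ and on which this statement holds.

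Remove any family of lines, of which at most $\delta\rho^d$ start in $B_4$. Let $u$ be any function on the remaining wires that is averaged at marks joining two remaining lines and is carried along the lines at other marks. Let $D=\sum\alpha_j^2$ over the averaging marks in $B_3\times[0,\rho^2]$. Then there is a number $\varphi$ such that
$$|u(x,0+)-\varphi|^2\le C\rho^{-d}D\tag{9}$$
for all but $\gamma\rho^d$ sites $x\in B_1$. Removed sites count among the exceptions.

**Proof.** Put $M=\rho^d$. We use only times up to $\tau=\rho^2/A^2$, with $A$ a large power of two. Close $B_5$ into a torus $\mathbb T$. Call a configuration on $\mathbb T$ *mixing* if it has these two properties:

(a) $n_{\rm mv}\le\delta M$.

(b) Suppose the lines are coloured $X,Y,Z$ so that at all times $B_2$ contains at least $\gamma M/4$ lines of each colour $X,Y$, and at most $5\delta M$ of colour $Z$. Then some mark in $B_2$ joins an $X$-line to a $Y$-line.

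*Step 1: if $\delta=c_\gamma/A^2$, then (b) fails with probability at most $e^{-M}$.*

Divide $B_2$ into $q^d$ cells of side $r=4\rho/q$. Put $\gamma'=\gamma/(2\cdot4^{d+1})$. An $X$-cell is one in which colour $X$ has density at least $\gamma'$, and $Y$-cells are defined likewise. Under the hypothesis of (b) there are always at least $\gamma'q^d$ cells of each kind, and at most $10\delta q^d$ cells of neither kind.

Call an $X$-cell *mixed* if it equals or adjoins a $Y$-cell. Join each $X$-cell to each $Y$-cell by the path that changes the coordinates in order. Every such path contains a mixed cell or a cell of neither kind. Each cell lies on at most $dq^{d+1}$ paths. So if $\delta q$ is a small enough constant, there are always at least $cq^{d-1}$ mixed cells.

The colouring evolves with generator $-H$, where $H=\sum(1-T_{xy})$ acts on functions of colourings of $\mathbb T$. Let $V$ count the $X$–$Y$ edges in $B_2$. For a union $S$ of two adjacent cells, with colour counts $n_X,n_Y$, we claim the operator inequality
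$$n_Xn_Y\le Cr^{d+2}(H_S+V_S).\tag{10}$$
Given an $X$ at $x$ and a $Y$ at $y$, move the $X$ by swaps along the coordinate path until it adjoins $y$. For the successive colourings $\zeta_0,\dots,\zeta_n$, with $n\le Cr$, and any real $f$,
$$f(\zeta_0)^2\le2f(\zeta_n)^2+2n\sum_i\big(f(\zeta_i)-f(\zeta_{i-1})\big)^2.$$
Sum over $\zeta_0$, $x$ and $y$. Each edge lies on at most $Cr^{d+1}$ paths, and (10) follows.

Summing (10) over $S$ gives $H+V\ge F$, where $F$ is $cr^{d-2}$ times the number of mixed cells. Given the swaps, the probability that no "stay" mark in $B_2$ joins $X$ to $Y$ is $e^{-\int V\,dt}$. By the Feynman–Kac formula, for each initial colouring,
$$E_0\,e^{\int_0^\tau(F-V)\,dt}\le3^{|\mathbb T|/2}\,\|e^{-\tau(H+V-F)}\|\le3^{|\mathbb T|/2}.$$
Summing over initial colourings, (b) fails with probability at most
$$3^{3|\mathbb T|/2}\exp(-cr^{d-2}q^{d-1}\tau)\le\exp(CM-cqM/A^2).$$
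Take $q/A^2$ to be a large power of two depending only on $\gamma$ and $d$. This proves Step 1.

Together with Lemma 2, for large $A$ we obtain
$$P_0(\text{not mixing})\le e^{-A\delta M/8}+e^{-M}.\tag{11}$$

*Step 2: definition of Reg, and resampling.*

A *segment* is a maximal piece of a line in $B_4\times[0,\tau]$. Number the segments that visit $B_3$ in order of first visit, breaking ties at time zero in a fixed way. Define Reg by two requirements:

- At most $\delta M$ of these segments begin after time zero.
- Whenever at most $2\delta M$ of these segments are removed, the conclusion (9) holds for every $u$ obeying the rules at the marks inside $B_3\times[0,\tau]$, with $D$ summed up to time $\tau$.

This event depends only on the stated marks and implies the statement of the lemma. The first requirement follows from (a), because a segment that begins after time zero travels distance $\rho$ to reach $B_3$.

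When the first requirement holds, there are at most $CM$ numbered segments. Hence there are at most $(C/\delta)^{2\delta M}$ choices for the index set $I$ of removed segments.

For a fixed $I$, toss new coins at all marks inside $B_3\times[0,\tau]$ that touch no removed segment. Whether a mark is resampled is determined by its position and the past. So the new configuration again has law $P_0$. The removed segments keep their trajectories inside $B_3$.

Step 3 shows that if (9) fails for $I$ and some $u$, then the new configuration is non-mixing with conditional probability at least $1/2$. Granting this, (11) gives
$$P_0(\mathrm{Reg}^c)\le\big(1+2(C/\delta)^{2\delta M}\big)\big(e^{-A\delta M/8}+e^{-M}\big).$$
Since $\delta=c_\gamma/A^2$, this is at most $e^{-cM}$ when $A$, and then $\rho$, are large.

*Step 3: the Poincaré inequality.*

Fix the original configuration, $I$ and $u$. From each remaining site of $B_3$ at time $\tau$, follow the new line backward. Stop at time zero or at the first mark on an edge leaving $B_3$. Along this line $u$ is a martingale in the new coins, with increments $\pm\alpha_j/2$. At most two lines use each mark. By Doob's inequality, the expected sum over lines of the squared maximal deviations is at most $2D$.

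Put $z^2=4D/(\delta M)$. With probability at least $1/2$, at most $\delta M$ lines have deviation larger than $z$. Suppose that this happens and that the new configuration is mixing. We deduce (9).

Call a new line *plain* if it visits $B_2$, completes no move, is not removed, and has deviation at most $z$. A line that visits $B_2$ and completes no move stays in the interior of $B_3$ throughout. All but $4\delta M$ of the lines visiting $B_2$ are plain. Label each plain line by its value of $u$ at time $0+$. Two plain lines sharing a mark have the same value just after it, so their labels differ by at most $4z$.

Plain lines starting in $B_1$ remain in $B_2$. Let $v_-$ and $v_+$ be the $\lceil\gamma M/4\rceil$-th lowest and highest of their labels. Suppose that $v_+-v_->4z\lceil10^d/\delta\rceil$. Then $(v_-,v_+)$ contains a closed interval of length $4z$ holding the labels of at most $\delta M$ plain lines. Colour the plain lines above it $X$, those below it $Y$, and all other lines $Z$. This colouring contradicts (b).

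Therefore $v_+-v_-\le4z\lceil10^d/\delta\rceil$. So (9) holds with $\varphi=v_-$, apart from at most $\gamma M/2+4\delta M\le\gamma M$ sites. ∎

## 5. Large scales and existence of degenerate states

Suppose finitely many points of $\mathbb Z^d$ are called *bad* and the rest *good*. For a function $\varphi$ on the good points, let $\mathcal E(\varphi)=\sum(\varphi(b)-\varphi(b'))^2$, summed over adjacent good pairs. The following deterministic lemma is where $d\ge3$ is needed.

**Lemma 5.** Let $d\ge3$. There are $C=C(d)$ and families $\mathcal W_J$, $J\ge0$, with $|\mathcal W_J|\le C^{2^J}$, whose members are sets of $2^J$ points at mutual distances greater than 10, such that the following holds.

If $0$ is bad, then for some $J$ there is $W\in\mathcal W_J$ consisting of bad points $w$, each with a good neighbour $w'$, such that
$$\sum_{w\in W}|\varphi(w')|\le C\sqrt{|W|\,\mathcal E(\varphi)}\tag{12}$$
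for every finitely supported $\varphi$.

**Proof.** *Coarse graining.* Fix a large integer $\ell$ and put $Q(v)=\{y:|y-\ell v|\le\ell\}$. Level 0 is the given configuration. Call $v\in\mathbb Z^d$ bad at level $j+1$ if the level-$j$ bad points in $Q(v)$ have diameter greater than 10. At all high enough levels there are no bad points.

If $v$ is good at level $j+1$, delete from $Q(v)$ a cube of diameter 10 containing its level-$j$ bad points, if there are any. Call the remainder $Q^\circ(v)$. It is connected and has Poincaré constant at most $C\ell^2$, with $C$ independent of $\ell$. Indeed, the shell around the deleted cube within $Q(v)$ is connected and of bounded size. So a function extends across the cube with its energy multiplied by at most a constant.

Put $\varphi_0=\varphi$, and let $\varphi_{j+1}(v)$ be the mean of $\varphi_j$ on $Q^\circ(v)$. Let $\mathcal E_j$ be the energy of $\varphi_j$ on the level-$j$ good points. For adjacent good $v,v'$, the sets $Q^\circ(v)$ and $Q^\circ(v')$ share at least $\ell^d$ points. The Poincaré inequality therefore gives $\mathcal E_{j+1}\le C\ell^{2-d}\mathcal E_j$. Fix $\ell$ so that
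$$\mathcal E_j\le4^{-j}\mathcal E_0.$$
From now on constants may depend on $\ell$.

*The root.* Let $J$ be the highest level that has a bad point within distance 10 of the origin. For $j>J$, the level-$j$ origin lies in $Q^\circ(0)$, so $|\varphi_j(0)-\varphi_{j+1}(0)|\le C\mathcal E_j^{1/2}$. Also $\varphi_j(0)\to0$, because the supports eventually lie in $\{|v|\le1\}$ and $\mathcal E_j\to0$.

At level $J$, walk inside $Q(0)$ from $Q^\circ(0)$ to the first bad point $v$. The preceding point $v'$ is good, and $|\varphi_J(v')|\le C2^{-J}\mathcal E_0^{1/2}$. The pair $(v,v')$ is the root of a binary tree.

*Branching.* Let $(v,v')$ be an adjacent bad–good pair at level $j\ge1$. In the box $S_v=Q(v)\cup Q(v')$, let $\mathcal C$ be the component of level-$(j-1)$ good points that contains $Q^\circ(v')$.

The bad points of $S_v$ adjacent to $\mathcal C$ have diameter greater than 10. Otherwise they would lie in a cube of diameter 10. The complement of this cube in $S_v$ is connected, so it would lie in $\mathcal C$, and $v$ would be good.

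Choose two such points $y$ at distance greater than 10, each with a neighbour $y'\in\mathcal C$. These pairs are the children of $(v,v')$. They satisfy
$$|\varphi_{j-1}(y')-\varphi_j(v')|\le C\,\mathcal E_{j-1}(S_v)^{1/2},$$
where the energy is restricted to $S_v$.

A descendant of $v$ that is $i$ levels lower lies within distance $3\ell^i$ of $\ell^iv$. Hence the bad points chosen at any one level are more than 10 apart, and their boxes $S_v$ are disjoint.

Let $W$ be the set of leaves. Each vertex of the tree has boundedly many possible positions given its parent, which gives the bound on $|\mathcal W_J|$. Level $j$ has $2^{J-j}$ vertices, each with $2^j$ leaves. By Cauchy–Schwarz,
$$\sum_{w\in W}|\varphi(w')|\le C\mathcal E_0^{1/2}+C\sum_{j=1}^J2^j\,2^{(J-j)/2}\mathcal E_{j-1}^{1/2}\le C2^{J/2}\mathcal E_0^{1/2}.\qquad∎$$

**Proof of Theorem 2.** Apply Lemma 4 with $\gamma_0=\eta/2$, and let $\delta_0$ be the resulting $\delta$. Put $\gamma_1=\delta_0/4^{d+1}$. For a *block* $b\in\mathbb Z^d$ write $B_j^b=Rb+B_j(R)$. We use the following terms.

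- The block $b$ is *regular* if the translates by $Rb$ of both $\mathrm{Reg}(R,\gamma_0)$ and $\mathrm{Reg}(4R,\gamma_1)$ occur.
- It is *good* if $B_4^b$ misses $\Lambda$, or if it is regular and $B_4^b$ contains at most $\delta_0R^d$ holes.
- Otherwise it is *bad*.

Fix a set $W$ of $n$ blocks at mutual distances greater than 10, whose boxes $B_4^w$ meet $\Lambda$. We bound the probabilities of two events.

*First event: all blocks of $W$ are irregular.* At least $cn$ of them have disjoint boxes $B_{20}^w$, and under $P_0$ these are independent. Use Lemma 4, inequality (8), and Lemma 3 with $\rho=4R$ and small $\epsilon$. For large $R$ the probability of this event is at most $e^{-cnR^d}$.

*Second event: all blocks of $W$ are regular and bad, and have good neighbours satisfying (12) with constant $2C$.* Apply Section 3 with the deterministic sets
$$U_0=\Lambda\cap\bigcup_{w\in W}B_4^w,\qquad U=\Lambda\cap\bigcup_{w\in W}B_{16}^w.$$
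The boxes $B_4^w$ are disjoint, so on this event (4) gives
$$\Phi(\xi^*)\ge\kappa\delta_0nR^d.\tag{13}$$

Now let $u$ be the solution at $\xi=0$. Every removed line starts at a hole. So Lemma 4 at scale $R$ applies to each good block $b$ whose box $B_4^b$ meets $\Lambda$, and gives a number $\varphi(b)$. For the other good blocks $u(\cdot,0+)=0$ on $B_1^b$, and we put $\varphi(b)=0$.

The boxes $B_1^b$ of two adjacent good blocks share a site that is exceptional for neither. The boxes $B_3^b$ have bounded overlap. Hence (9) and (4) give
$$\mathcal E(\varphi)\le CR^{-d}\sum_j\alpha_j^2\le C\kappa n.$$
By (12), $\sum_w|\varphi(w')|\le C\sqrt\kappa\,n$.

No removed line starts in $B_{16}^w$. Thus Lemma 4 also applies at scale $4R$ around each $w\in W$, and its exceptional set in $B_4^w$ has at most $\delta_0R^d/4$ sites. Compare its constant with $\varphi(w')$ at a site of $B_1^{w'}\subset B_4^w$ that is exceptional for neither application. Off the exceptional set in $B_4^w$ we obtain
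$$u(x,0+)\le|\varphi(w')|+C(R^{-d}D_w)^{1/2},$$
where $D_w$ is the sum of $\alpha_j^2$ over the gates in $B_{12}^w$.

By (4), $\sum_wD_w\le C\kappa nR^d$. On $U$ we also have $u(x,0-)\le u(x,0+)\le1$. Therefore
$$\Phi(0)\le\kappa nR^d\big(\delta_0/4+C\sqrt\kappa\big).$$
Fix $\kappa$, independently of $R$, so that the bracket is at most $\delta_0/2$. By (13), the second event then implies
$$\Phi(\xi^*)-\Phi(0)\ge\kappa\delta_0nR^d/2.$$

Apply (5) with $k=4\kappa n(32R)^d$, and bound $h_U$ by Lemma 3 with $\rho=4R$. The probability of the second event is at most
$$2e^{-\epsilon n(4R)^d}+(N/\kappa)^{\epsilon n(4R)^d}e^{-c\kappa\delta_0^2nR^d}.$$
For small $\epsilon$ and large $R$, this is again at most $e^{-cnR^d}$.

*Conclusion.* If a given block is bad, Lemma 5, translated to that block, supplies a set of $2^J$ bad blocks. At least half of them are irregular, or at least half are regular. That subset realizes the first or the second event. Hence
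$$P(b\text{ is bad})\le2\sum_{J\ge0}(2C)^{2^J}e^{-c2^{J-1}R^d}\le\eta/2$$
for large $R$. The cell $Rb+[0,R)^d$ of a good block contains at most $\delta_0R^d\le\eta R^d/2$ holes. Summing over the cells of $\Lambda$ proves Theorem 2, and with it Theorem 1. ∎

## 6. Excitation spectra of the degenerate states

Since $m>0$ is now established, the sum-rule method of Wagner [15] gives unconditional information on the excitations. By symmetry, a source proportional to a rank-one projector minus $I/N$ may be taken to be $a=|1\rangle\langle1|-I/N$.

Fix $\alpha\in\{2,\dots,N\}$ and $\mathbf k\ne0$, and put
$$L_x=|\alpha\rangle\langle1|_x,\qquad A_{\mathbf k}=|\Lambda|^{-1/2}\sum_xe^{i\mathbf k\cdot x}L_x,\qquad\varepsilon(\mathbf k)=2\sum_{i=1}^d(1-\cos k_i).$$
Let $E_i$ and $w_i$ be the eigenvalues and Gibbs weights of $H_\nu=H_\Lambda-\nu\sum a_x$. The spectral measure of the transverse response is
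$$\chi=\sum_{i,j}(w_i-w_j)\,|\langle j|A_{\mathbf k}|i\rangle|^2\,\delta_{E_j-E_i}.$$
It has the same sign as the frequency $\omega$.

**Theorem 3.** In the quasiaverage limit, taken along convergent subsequences,
$$\int d\chi\to m,\qquad\int\omega\,d\chi\to\varsigma\,\varepsilon(\mathbf k),\qquad1-6(1-m)\le\varsigma\le1,$$
with $\varsigma$ independent of $\mathbf k$. For every $K>0$, the limiting absolute weight at $|\omega|>K\varepsilon(\mathbf k)$ is at most $1/K$. The limiting weight in $0<\omega\le K\varepsilon(\mathbf k)$ is at least $m-1/K$.

**Proof.** The total weight is $\langle[A_{\mathbf k}^*,A_{\mathbf k}]\rangle=g_{11}-g_{\alpha\alpha}$, which tends to $m$ by (2). The first moment is $\langle[A_{\mathbf k}^*,[H_\nu,A_{\mathbf k}]]\rangle$. The source contributes $\nu(g_{11}-g_{\alpha\alpha})$ to it, which tends to zero.

On a bond, $T_{xy}$ commutes with $L_x+L_y$ and anticommutes with $Y=L_x-L_y$. The cross term in the double commutator is a multiple of a real antisymmetric matrix. Its expectation vanishes, because the Gibbs operator is real and symmetric. The remaining terms sum to $\varepsilon(\mathbf k)\langle O\rangle$, where
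$$O=\tfrac12T_{xy}(Y^*Y+YY^*).$$

The eigenvalues of $O$ lie in $\{1,\pm\frac12,0,-2\}$, and $O|11\rangle=|11\rangle$. By (2), the limiting probability of $|11\rangle$ is at least $1-2(1-m)$. This gives the bounds on $\varsigma=\lim\langle O\rangle$. The last two assertions follow from Markov's inequality, since $\omega\,d\chi=|\omega|\,d|\chi|$. ∎

Thus for $d\ge3$ and low temperature, each of the $N-1$ transverse channels has mean frequency $(\varsigma/m)\,\varepsilon(\mathbf k)$, and $\varsigma/m\to1$ as $\beta\to\infty$. The weight at $|\omega|\ge c|\mathbf k|$ vanishes as $\mathbf k\to0$. For $s=1$ this agrees with the two quadratic modes predicted by Goldstone counting [16]. It applies also to the T-even nematic state, in contrast with the linear nematic spectrum found in [1] for SO(3) exchange.

We have shown that the spin 1 magnet with ferromagnetic SU(3) exchange has degenerate equilibrium states of both time-reversal signatures at low positive temperature, and that (2) gives the order parameter for every uniform source. The proof yields no useful numerical value of the ordering temperature. It does not establish a sharp magnon line, and it does not cover $J_1\ne J_2$.

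## References

1. M.Y. Kovalevsky, A.V. Glushchenko, *Quantum states, symmetry and dynamics in degenerate spin s=1 magnets*, arXiv:1312.3799.
2. M.Y. Kovalevsky, A.V. Glushchenko, arXiv:1312.5828.
3. M.Yu. Kovalevsky, Teor. Mat. Fiz. 186 (2016) 456.
4. A.V. Glushchenko, M.Y. Kovalevsky, East Eur. J. Phys. 4(2) (2017) 4.
5. K. Tanaka, A. Tanaka, T. Idogaki, J. Phys. A 34 (2001) 8767; D. Ueltschi, J. Math. Phys. 54 (2013) 083301; B. Lees, arXiv:1507.04942.
6. D. Ueltschi, *Ferromagnetism, antiferromagnetism, and the curious nematic phase of S=1 quantum spin systems*, arXiv:1406.2366.
7. J.E. Björnberg, J. Fröhlich, D. Ueltschi, Commun. Math. Phys. 375 (2020) 1629.
8. OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint, 24 September 2026, github.com/openai/math.
9. A. Mishra, A. Senthilkumar, *Néel order at strong coupling in the half-filled Hubbard model*, arXiv:2612.23527.
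10. B. Tóth, Lett. Math. Phys. 28 (1993) 75.
11. *Infinite cycles and the Poisson–Dirichlet law for random interchange*, arXiv:2612.42698.
12. M. Dereziński, F. Liang, M.W. Mahoney, Adv. Neural Inf. Process. Syst. 33 (2020).
13. C. Kipnis, S. Olla, S.R.S. Varadhan, Comm. Pure Appl. Math. 42 (1989) 115.
14. A.-S. Sznitman, Invent. Math. 187 (2012) 645.
15. H. Wagner, Z. Phys. 195 (1966) 273.
16. H. Watanabe, H. Murayama, Phys. Rev. Lett. 108 (2012) 251602; Y. Hidaka, Phys. Rev. Lett. 110 (2013) 091601.
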